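\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.05in]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bs}{\boldsymbol}
\newcommand{\bfd}{\mathbf d}
\newcommand{\se}{\mathsf e}
\newcommand{\sq}{\mathsf q}
\newcommand{\spp}{\mathsf p}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\DD}{\mathsf D}
\newcommand{\EE}{\mathsf E}
\newcommand{\ul}{u_{\mathrm L}}
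\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Collisions of kink clusters]{Inelastic collisions of kink clusters\\ for scalar fields in dimension 1+1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A kink $n$-cluster is a solution of a scalar field equation on the line which splits, as $t\to\infty$, into $n$ alternating kinks and antikinks with vanishing velocities. We study these solutions in the opposite time direction, in which the kinks collide. For the $\phi^4$ model, and for all analytic potentials outside an explicit hypersurface containing sine-Gordon, we prove that the collision is inelastic for every $n\geq2$ and every cluster. A positive amount of energy is ejected on each side at a positive speed, and the $n$ kinks never form again. We deduce a one-pass theorem: a solution which leaves the vicinity of the state made of $n$ infinitely separated kinks cannot come back to it.

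The proof does not describe the collision. We continue the cluster to complex times and show that, if nothing is ejected, its spatial tails are polynomials multiplied by exponentials. Matched expansions across the $n$ kinks then produce a logarithm in the tails. For the $\phi^4$ model its coefficient comes from the obstruction in the Painlev\'e test.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
We consider real solutions of
\begin{equation}\label{eq:csf}
\Box\phi+U'(\phi)=0,\qquad \Box:=\p_t^2-\p_x^2,\qquad (t,x)\in\R\times\R,
\end{equation}
under the following standing assumptions:
\begin{itemize}
\item $U\in C^\infty(\R;[0,\infty))$ is even and positive on $(-1,1)$, with $U(1)=0$ and $U''(1)=1$;
\item $U$ is real-analytic in a neighborhood of $[-1,1]$;
\item $U''>0$ at every zero of $U$, and $\int_0^\infty\sqrt U=\infty$.
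\end{itemize}
The main examples are the $\phi^4$ model, $U=\frac18(1-\phi^2)^2$, and the sine-Gordon equation, $U=\pi^{-2}(1+\cos\pi\phi)$. We write $\bs\phi=(\phi,\p_t\phi)$. The conserved energy is
\[
E(\bs\phi)=\frac12\|\p_t\phi\|_{L^2}^2+E_p(\phi),\qquad E_p(\phi)=\int_\R\Big(\frac12(\p_x\phi)^2+U(\phi)\Big)\ud x .
\]
All our solutions have finite energy and limits in $\{-1,1\}$ at spatial infinity. They are global, and bounded by a constant depending on the energy.

The kink $H$ is the odd solution of $H'=\sqrt{2U(H)}$. It satisfies $1-H(x)\sim\kappa e^{-x}$ as $x\to\infty$, for some $\kappa>0$. Two numbers will matter:
\[
M:=E_p(H)=\int_{-1}^1\sqrt{2U},\qquad \Lambda:=\frac{5U'''(1)^2-3U''''(1)}{24}.
\]
The first is the mass of the kink. The second measures the nonlinear frequency shift of small oscillations about the vacuum.

\subsection{Kink clusters and the collision problem}
Fix $n\geq 2$. For positions $\vec a\in\R^n$, set
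\[
H(\vec a;x):=1+\sum_{j=1}^n(-1)^j\big(H(x-a_j)+1\big).
\]
Let $\bs H(\vec a,\vec v)$ be the element of the phase space obtained by boosting the $j$th kink to velocity $v_j$, and let
\[
\bfd(\bs\phi_0):=\inf_{\vec a,\vec v}\Big(\|\bs\phi_0-\bs H(\vec a,\vec v)\|_{H^1\times L^2}^2+\sum_{j<n}e^{a_j-a_{j+1}}+|\vec v|^2\Big).
\]
A \emph{kink $n$-cluster} is a solution such that $\bfd(\bs\phi(t))\to0$ as $t\to\infty$. It has energy $nM$ and zero momentum. Jendrej, Kowalczyk and Lawrie \cite{JKL} classified these solutions for $n=2$. Jendrej and Lawrie \cite{JL} treated all $n$ and showed that they form an $n$-dimensional manifold. Throughout the paper,
\[
z_j:=2j-n-1,\qquad \sigma_j:=j(n-j).
\]

\begin{theorem}[{\cite[Lemma 1.5 and Theorems 1, 3, 4]{JL}}]\label{thm:JL}
For $\bfd(\bs\phi_0)$ small there are positions $\vec a(\bs\phi_0)$, continuous in $\bs\phi_0$, which together with suitable velocities realize $\bfd(\bs\phi_0)$ up to a constant factor. The following hold.
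\begin{enumerate}[(i)]
\item If $\phi$ is a kink $n$-cluster and $\vec a(t)=\vec a(\bs\phi(t))$, then $\|\phi(t)-H(\vec a(t))\|_{H^1}=o(t^{-1})$ and
\[
a_{j+1}(t)-a_j(t)=y_j(t)+o(1),\qquad y_j(t):=\log\big(2\kappa^2t^2/(M\sigma_j)\big).
\]
\item There is $\eta_0>0$ such that, if $t_0$ is large and $|a_{j+1}-a_j-y_j(t_0)|<\eta_0$ for all $j$, then exactly one kink $n$-cluster satisfies $\vec a(\bs\phi(t_0))=\vec a$ and $\bfd(\bs\phi(t))<\eta_0$ for $t\geq t_0$.
\item Let $\eta$ be small and let $\phi_m$ be solutions with $\bfd(\bs\phi_m(t))\leq\eta=\bfd(\bs\phi_m(0))$ on $[0,T_m]$ and $\bfd(\bs\phi_m(T_m))\to0$. Along a subsequence, $\bs\phi_m(0)$ is, up to $o(1)$ in $H^1\times L^2$, a signed superposition of translates of fixed initial data of kink clusters. These clusters have $n$ kinks in total, and their mutual distances tend to infinity.
\end{enumerate}
\end{theorem}

When time is run backward, the kinks of a cluster approach each other and the modulation analysis of \cite{JL} stops. What happens next is the \emph{kink collision problem}, which is left open there. For sine-Gordon the collision can be elastic: the $2$-cluster $1-\frac4\pi\arctan(t/\cosh x)$ consists of two kinks as $t\to-\infty$ as well. The folklore conjecture recorded in \cite{JKL} predicts inelastic collisions in non-integrable models. There is no small parameter in this problem, because the attraction accelerates the kinks to speeds of order one before they meet.

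\subsection{Main results}
We assume that
\begin{equation}\label{eq:N}
\Lambda M\neq1,\qquad\text{or}\qquad U(\phi)=\tfrac18(1-\phi^2)^2\ \text{ on }[-1,1].
\end{equation}
Sine-Gordon satisfies $\Lambda M=1$. So does the $\phi^4$ model, for which $\Lambda=\frac32$ and $M=\frac23$, and this is why it is listed separately.

\begin{mainthm}[Inelasticity of the collision]\label{thm:main}
Assume \eqref{eq:N}. Let $n\geq2$ and let $\phi$ be any kink $n$-cluster. There exist $v,c>0$ such that, for all sufficiently negative $t$, each of the regions $x>v|t|$ and $x<-v|t|$ contains energy at least $c$, and
\begin{equation}\label{eq:loss}
E_p(\phi(t))\leq nM-c .
\end{equation}
\end{mainthm}

A transition between $-1+\eps$ and $1-\eps$ costs potential energy $M-O(\eps^2)$. Hence \eqref{eq:loss} leaves room for fewer than $n$ kinks. In the $\phi^4$ model their number has the parity of $n$, so at least one kink-antikink pair is destroyed permanently.

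By Theorem~\ref{thm:JL}\,(iii), clusters govern every exit from the multikink regime. This gives a statement about all solutions near the energy $nM$.

\begin{mainthm}[One-pass theorem]\label{thm:onepass}
Assume \eqref{eq:N} and let $n\geq2$. For every sufficiently small $\eta>0$ there exist $\delta,c,T>0$ with the following property. If $\phi$ solves \eqref{eq:csf} and
\[
t_0<t_1,\qquad\bfd(\bs\phi(t_0))\leq\delta,\qquad\bfd(\bs\phi(t_1))\geq\eta,
\]
then $\bfd(\bs\phi(t))>\delta$ for all $t\geq t_1$, and $E_p(\phi(t))\leq nM-c$ for all $t\geq t_1+T$.
\end{mainthm}

Thus $n$ slow kinks which collide cannot all come out again, whatever their relative positions and even in the presence of small radiation. The loss $c$ does not shrink with the incoming velocities.

Condition \eqref{eq:N} is easy to check. In the double sine-Gordon family it isolates the integrable equation.

\begin{maincor}\label{cor:dsg}
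Let $U(\phi)=\pi^{-2}(1+\cos\pi\phi)\big(1+a(1+\cos\pi\phi)\big)$ with $a>-\frac12$. Theorems~\ref{thm:main} and \ref{thm:onepass} apply for every $a\neq0$.
\end{maincor}

\begin{remark}
We do not determine what carries the ejected energy. It may be radiation, localized oscillations or, for large $n$, surviving kinks. We also leave open the potentials with $\Lambda M=1$ other than $\phi^4$, and the non-analytic ones.
\end{remark}

\subsection{Structure of the paper and main ideas}
In Section~\ref{sec:complex} we extend every cluster holomorphically to a sector of complex times of opening larger than $\pi$. On nearly vertical lines in this sector, \eqref{eq:csf} is elliptic. The kinks are then located near the complex points $z_j\log t$, so the $x$-axis is replaced by a contour passing through them.

Section~\ref{sec:convex} shows that the second primitive of the energy density is almost convex along timelike lines. No smallness is needed, and this is our only tool that sees the collision.

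In Section~\ref{sec:tail} we suppose that no energy is ejected as $t\to-\infty$. We upgrade this qualitative information to exponential decay. The tail of the solution is then governed by an entire solution of the Klein--Gordon equation, of exponential type zero in time. Section~\ref{sec:complex} bounds it on a half-plane, so it equals $P(t,x)e^{-x}$ with $P$ a polynomial.

In Section~\ref{sec:log} we show that the two tails cannot both have this form. We expand the solution near each kink in powers of $t^{-1}$ and $\log t$, and differentiate with respect to $\log t$. This yields a forced linearized Toda system whose solution would have to vanish at both ends of the chain, and it does not. The forcing is proportional to $\Lambda M-1$. For $\phi^4$ it appears two orders later, as a residue at the complex poles of the kink. The proofs are completed in Section~\ref{sec:proofs}.

\subsection{Further discussion and related results}
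The capture of slow kink-antikink pairs is a classical numerical observation \cite{CSW,KG}; see \cite{MSZDZ} for simulations with more kinks. Moutinho \cite{Mou} proved that slow collisions of two repelling $\phi^6$ kinks, which stay far apart, are almost elastic. Multikinks with distinct velocities were constructed by Chen and Jendrej \cite{CJ}. For the stability of one kink, see \cite{KMM,CLY}. We know of no earlier inelasticity theorem for clusters of three or more kinks.

For other equations, inelasticity was proved by Martel and Merle for quartic gKdV \cite{MM11,MM15} and for the critical wave equation \cite{MM18}, and by Jendrej and Lawrie for two-bubble wave maps \cite{JL18}. The idea of detecting inelasticity in the spatial tails, without following the collision, appears in \cite{MM15}. One-pass theorems originate in the work of Nakanishi and Schlag \cite{NS} on unstable ground states.

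Several of our tools have antecedents. At imaginary times \eqref{eq:csf} is the Allen--Cahn equation, whose solutions with Toda interfaces were constructed in \cite{dPKPW}. The frequency splitting used to propagate exponential weights is modeled on Kenig, Ponce and Vega \cite{KPV}. Expansions in powers of $e^{-x}$ were used for breathers by Kichenassamy \cite{Kich}. The computation in Lemma~\ref{lem:residue} is the Painlev\'e test of Weiss, Tabor and Carnevale \cite{WTC}. Failure of this test is a well-known formal sign of non-integrability, and here it is turned into a statement about real solutions.

\subsection{Notation}
We write $\la y\ra=(1+y^2)^{1/2}$. The energy density, momentum density and pressure are
\[
\se=\tfrac12(\phi_t^2+\phi_x^2)+U(\phi),\qquad\sq=-\phi_t\phi_x,\qquad\spp=\tfrac12(\phi_t^2+\phi_x^2)-U(\phi).
\]
They satisfy $\se_t+\sq_x=0$, $\sq_t+\spp_x=0$ and $|\sq|,|\spp|\leq\se$. We set $E_+(t,x):=\int_x^\infty\se(t,y)\ud y$. By \emph{finite speed} we mean that the energy of an interval at time $t$ is at most the energy of its $|t-t'|$-neighborhood at time $t'$.

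The linearized Toda matrix is
\[
(\cU b)_j:=\sigma_j(b_j-b_{j+1})+\sigma_{j-1}(b_j-b_{j-1}),\qquad 1\leq j\leq n.
\]
By \cite[Proposition 11.3]{JL}, its eigenvalues are $m(m+1)$ for $0\leq m<n$. The $m$th eigenvector is the orthogonal polynomial of degree $m$ on $\{z_1,\dots,z_n\}$, and has the parity of $m$.

\section{Kink clusters at complex times}\label{sec:complex}

\begin{proposition}\label{prop:holo}
Let $\phi$ be a kink $n$-cluster and $u:=\phi-(-1)^n$. Then $a_j(t)=z_j\log t+O(1)$. For every $\theta\in(0,1)$ there are $\beta,C>0$ such that $u$ extends holomorphically to
\[
|t|>C,\qquad|\arg t|<\tfrac\pi2+\tfrac\beta2,\qquad\Re x>C\log|t|,\qquad|\Im x|<1,
\]
and satisfies $|u(t,x)|\leq|t|^Ce^{-\theta\Re x}$ there.
\end{proposition}

\begin{proof}
We construct holomorphic clusters and then use uniqueness. Below, $\beta$ is small, $T$ is large, and $o(1)$ refers to $T\to\infty$.

\smallskip\noindent\textbf{Step 1.} (Contours.)
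Set
\[
\gamma(\tau):=i\tau-\beta(\la\tau\ra-1),\qquad\Sigma:=\{\lambda+\gamma(\tau):\lambda>T,\ \tau\in\R\}.
\]
The domain $\Sigma$ is invariant under dilations by factors larger than $1$. Let $\chi$ be smooth, odd and non-decreasing, with $\chi(s)=s$ on $[-n,n]$ and $\chi(s)=\chi_\infty$ for $s\geq n+1$. For $t\in\Sigma$, we let $x$ run over the contour
\[
x=X(t,s):=s+\chi(s)\log t,\qquad s\in\R.
\]
A function of $(t,s)$ is called holomorphic if it is so in $t$ for fixed $s$. The derivatives in $\Box$ are defined by the chain rule:
\[
\p_x=(1+\chi'\log t)^{-1}\p_s,\qquad\p_t=\p_t|_s-t^{-1}\chi\,\p_x.
\]
We use the bilinear pairing $\la f,g\ra:=\int fg\,\p_sX\ud s$, for which the Leibniz rule in $t$ and integration by parts in $x$ hold.

Fix $a_j^0(t)=z_j\log t+c^0_j$ with real constants such that $a^0_{j+1}-a^0_j=y_j$. Then
\begin{equation}\label{eq:im}
|\Im(X-a_j^0)|\lesssim\frac{1+|\Re(X-a_j^0)|}{\log T}.
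\end{equation}
The kink is analytic, and is a convergent power series in $e^{\mp\xi}$ as $\Re\xi\to\pm\infty$. It is therefore holomorphic on a set $|\Im\xi|<c(1+|\Re\xi|)$, where its exponential asymptotics remain valid. Hence $H(\vec a;X)$ is defined, with values close to $[-1,1]$, whenever $\vec a-\vec a^{\,0}\in\C^n$ is small.

\smallskip\noindent\textbf{Step 2.} (The linear problem.)
Let $h_j:=H'(X-a_j)$ and $\Pi_{\vec a}\,g:=C_0\sum_j\la g,h_j\ra h_j$. Consider
\[
\mathcal L:=\Box+U''(H(\vec a^{\,0}))+\Pi_{\vec a^{\,0}}.
\]
For fixed $\lambda$, we use the real coordinates $\tau$ and $r:=\Re X$. In these coordinates
\[
\p_x=\frac{1+\chi'\log|t|}{1+\chi'\log t}\,\p_r,\qquad\p_t=\frac1{\gamma'(\tau)}\p_\tau+O(|t|^{-1})\p_r .
\]
Thus $\p_x-\p_r$ and $\p_t+i\p_\tau$ have coefficients of size $O(\beta)+o(1)$ in $C^1$; here one uses $|\chi''|\lesssim\sqrt{\chi'}$, which holds because $\chi'\geq0$. Together with \eqref{eq:im}, this shows that $\mathcal L$ is within $O(\beta)+o(1)$, as an operator $H^2(\R^2)\to L^2(\R^2)$, of
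\[
-\p_\tau^2+\Big(-\p_r^2+U''\big(H(\Re\vec a^{\,0};r)\big)+C_0\sum_jH'(r-\Re a_j^0)\otimes H'(r-\Re a^0_j)\Big).
\]
For $C_0$ large, the operator in parentheses is coercive on $H^1(\R)$, uniformly in $\tau$, by \cite[Lemma 2.13]{JL}. So $\mathcal L$ is invertible, uniformly in $\lambda$.

Conjugation by the weight $|t|^{7/4}e^{-\eps\la\tau-\tau_0\ra}$, with $\eps$ small, is a further small perturbation. Hence $\mathcal L$ is also invertible for the uniformly local norms
\[
\|g\|_m:=\sup_{\lambda>T,\ \tau_0\in\R}|\lambda+\gamma(\tau_0)|^{7/4}\,\|g\|_{H^m(|\tau-\tau_0|<1,\ r\in\R)},
\]
and $\|\mathcal L^{-1}F\|_2\lesssim\|F\|_0$.

If $F$ is holomorphic, so is $g=\mathcal L^{-1}F$. Indeed, in the coordinates $(\tau,s)$ both $\mathcal L$ and $F$ are $C^1$ in $\lambda$, hence so is $g$. The Cauchy--Riemann operator $\p_\lambda-\gamma'(\tau)^{-1}\p_\tau$ commutes with $\mathcal L$. Applied to $g$, it gives a solution of the homogeneous equation which is uniformly locally in $H^1$, hence in $H^2$ by ellipticity. This solution vanishes.

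\smallskip\noindent\textbf{Step 3.} (The nonlinear problem.)
We look for holomorphic $\vec a=\vec a^{\,0}+b$ and $g$ such that $\psi:=H(\vec a)+g$ solves
\begin{equation}\label{eq:proj}
\Box\psi+U'(\psi)+\Pi_{\vec a}\,g=0.
\end{equation}
We measure $b$ by $\|b\|:=\sup_\Sigma(|b|+|tb'|+|t^2b''|)$, and work in a small ball $\|b\|+\|g\|_2\leq R$. With $H_j:=H(X-a_j)$, we have
\[
\Box H(\vec a)+U'(H(\vec a))=\sum_j(-1)^j\big((a_j')^2\p_xh_j-a_j''h_j\big)+\Big(U'(H(\vec a))-\sum_j(-1)^jU'(H_j)\Big).
\]
The last bracket is $O(|t|^{-2}\log|t|)$ in $L^2$. Its pairing with $(-1)^jh_j$ equals
\[
F_j(\vec a)+O(|t|^{-4}\log|t|),\qquad F_j(\vec a):=2\kappa^2\big(e^{a_j-a_{j+1}}-e^{a_{j-1}-a_j}\big),
\]
where terms involving $a_0$ or $a_{n+1}$ are omitted. These are \cite[Lemmas 2.6 and 2.8]{JL}. Their proofs use only Taylor's formula, the asymptotics of $H$, and the identity $\int H'(U''(H)-1)e^\xi\ud\xi=-2\kappa$. They therefore apply on our contour.

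It follows that \eqref{eq:proj} has the form $g=\mathcal L^{-1}\mathcal N(b,g)$, with $\|\mathcal N\|_0\lesssim R^2+T^{-1/8}$. Next we pair \eqref{eq:proj} with $h_j$ and use $\p_x^2h_j=U''(H_j)h_j$. For $m_j:=\la g,h_j\ra$ this gives
\begin{equation}\label{eq:mj}
m_j''+C_0Mm_j=(-1)^j\big(Ma_j''-F_j(\vec a)-\mathcal R_j(b,g)\big).
\end{equation}
The terms of $\mathcal R_j$ not containing $g$ are $O(|t|^{-4}\log|t|)$. The others are multiples of
\begin{gather*}
\la\p_tg,\p_th_j\ra,\qquad\la g,\p_t^2h_j\ra,\qquad m_i\la h_i,h_j\ra\quad(i\neq j),\\
\la U'(\psi)-U'(H(\vec a))-U''(H_j)g,h_j\ra .
\end{gather*}
So $\mathcal R_j=O(|t|^{-11/4})$. We require the right side of \eqref{eq:mj} to vanish, that is,
\begin{equation}\label{eq:b}
b''-t^{-2}\cU b=t^{-2}Q(b)+M^{-1}\mathcal R(b,g),
\end{equation}
where $Q(b)=O(|b|^2)$ and $\sum_jQ_j=0$.

Let $t_0:=2T$. On the $m$th eigenspace of $\cU$, the bounded solutions of $b''-m(m+1)t^{-2}b=f$ are
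\[
b(t)=\mathrm{const}\cdot t^{-m}-\frac1{2m+1}\Big(t^{-m}\int_{t_0}^ts^{m+1}f(s)\ud s+t^{m+1}\int_t^\infty s^{-m}f(s)\ud s\Big).
\]
We integrate along rays and circular arcs in $\Sigma$. Our sources are $O(|t|^{-2})$ for $m\geq1$ and $O(|t|^{-11/4})$ for $m=0$, so the result has finite norm.

Prescribe $b(t_0)=b_0$. Then \eqref{eq:proj} and \eqref{eq:b} form a fixed point problem. The map is the sum of a term $O(|b_0|)$ independent of $(b,g)$ and a holomorphic function of $(b,g)$ of size $O(R^2+T^{-1/8})$. By Cauchy's inequality it is a contraction on the ball of radius $R/2$, provided that $R$ is small, $|b_0|\leq\eta\ll R$ and $T$ is large. At the fixed point $m_j''+C_0Mm_j=0$ and $m_j\to0$, so $m_j=0$. Thus $\psi$ solves \eqref{eq:csf}.

\smallskip\noindent\textbf{Step 4.} (Identification.)
For real $b_0$ and $t$, the function $\psi$ is real, by uniqueness of the fixed point. It satisfies $\bfd(\bs\psi(t))\lesssim t^{-2}$. The map $b_0\mapsto\vec a(\bs\psi(t_0))-\vec a^{\,0}(t_0)$ is continuous and equals $b_0+o(1)$. By Brouwer's theorem, its image contains the ball of radius $\eta/2$.

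By Theorem~\ref{thm:JL}\,(i), for large $T$ the vector $\vec a(\bs\phi(t_0))-\vec a^{\,0}(t_0)$ lies in this ball, after a translation in $x$. By Theorem~\ref{thm:JL}\,(ii), $\phi$ is then one of the solutions $\psi$. In particular $a_j(t)=z_j\log t+O(1)$.

\smallskip\noindent\textbf{Step 5.} (Decay in space.)
For $s\geq n+1$ we have $u=O(|t|^{-1})$. Let $\tilde u$ be $u$ multiplied by a cutoff vanishing for $s\leq n+1$ and equal to $1$ for $s\geq n+2$. Then $(\Box+1+O(|t|^{-1}))\tilde u$ is supported in $n+1\leq s\leq n+2$ and is uniformly locally in $L^2$.

The operator $-\p_\tau^2-\p_r^2+1$ is invertible on the uniformly local spaces both with and without the weight $e^{\theta(r-\chi_\infty\log|t|)}$, and the two inverses agree. By the Neumann series, the same holds for our operator if $\beta$ is small and $T$ is large, depending on $\theta$. Hence $|u|\lesssim e^{-\theta s}$. Away from $\p\Sigma$, Cauchy's inequality and the equation give the same bound for $\p_su$.

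For large $s$, the Cauchy data $(u,\p_su)$ are thus small and holomorphic on large discs in $t$. The Cauchy--Kovalevskaya theorem extends $u$ to $|\Im s|<\pi\chi_\infty+1$, with the same bound up to a constant. Since $x=s+\chi_\infty\log t$, the proposition follows.
\end{proof}

By finite speed, the proposition implies that
\begin{equation}\label{eq:data}
\int_\R e^{2\theta|x|}\,\se(t,x)\ud x<\infty\qquad\text{for all }t\in\R\text{ and }\theta<1.
\end{equation}
Here and below, statements on the left side follow from the symmetry $\phi\mapsto(-1)^n\phi(t,-x)$.

\section{Almost convexity of the energy distribution}\label{sec:convex}

In this section $\phi$ is any solution with energy at most $E_0$, and constants depend on $U$ and $E_0$. By the conservation laws, there is a function $\Psi$ such that
\[
\p_x\Psi=-E_+,\qquad\p_t\Psi=\int_x^\infty\sq\ud y .
\]
We have $|\p_t\Psi|\leq E_+$ and $\p_x^2\Psi=\se$. Moreover,
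\begin{equation}\label{eq:hess}
(\p_t+v\p_x)^2\Psi=(\phi_x+v\phi_t)^2+(1-v^2)\Big(\frac12(\phi_t^2-\phi_x^2)-U(\phi)\Big).
\end{equation}

\begin{lemma}\label{lem:convex}
There are $C,S_0$ with the following property. Let $|v|\leq1$, let $I$ be an interval of length $S\geq S_0$, and set $h:=S^{6/7}$. Suppose that $E_+(t,x_0+vt-3h)\leq m$ for $t\in I$. Then $g(t):=\Psi(t,x_0+vt)$ exceeds its chord over $I$ by at most $Cmh$.
\end{lemma}

\begin{proof}
We may assume $0<m\leq E_0$. Let $r:=h^{1/5}$, and let $\Psi_r$ be the convolution of $\Psi$ with a non-negative mollifier in $(t,x)$ supported in the ball of radius $r$. Put $y:=x-x_0-vt$. On the rectangle $t\in I$, $|y|\leq h$, finite speed gives $|\p_x\Psi_r|\leq m$ and $|\Psi_r-\Psi|\lesssim mr$.

Let $\bar g$ be the chord and $t_c$ the midpoint of $I$. Consider a maximum point $(t_*,x_*)$, on this rectangle, of
\[
\Theta:=\Psi_r-\bar g(t)-\frac{my^2}h+\frac{mh(t-t_c)^2}{S^2}.
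\]
If $t_*\in\p I$, then $\Theta\lesssim mh$ everywhere and we are done. Suppose that $t_*$ is interior. The bound on $\p_x\Psi_r$ forces $|y|\leq h/2$ at the maximum. Thus, at this point,
\begin{equation}\label{eq:touch}
(\p_t+v\p_x)^2\Psi_r\leq-2mhS^{-2}=-2mh^{-4/3}.
\end{equation}

Maximality also gives
\[
\Psi_r(t_*,x_*+20r)+\Psi_r(t_*,x_*-20r)-2\Psi_r(t_*,x_*)\lesssim mr^2/h.
\]
Since $\p_x^2\Psi_r\geq0$, the integral of $\p_x^2\Psi_r(t_*)$ over $|x-x_*|\leq10r$ is $O(mr/h)$. So at some time within $r$ of $t_*$, the energy in $|x-x_*|\leq9r$ is $O(mr/h)$. By finite speed, the energy in $|x-x_*|\leq r$ is $O(mr/h)$ at all such times.

On this square, $\phi$ therefore differs from a zero of $U$ by a function $w$ with $\|w(t)\|_{H^1}^2\lesssim mr/h$. The last bracket in \eqref{eq:hess} equals $\frac14\Box(w^2)+O(|w|^3)$. After mollification we obtain
\[
(\p_t+v\p_x)^2\Psi_r(t_*,x_*)\geq-C\big(r^{-2}+(r/h)^{1/2}\big)\frac mh=-2Cmh^{-7/5}.
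\]
This contradicts \eqref{eq:touch} if $S_0$ is large.
\end{proof}

If $I$ is cut into two intervals of comparable lengths, the lemma says that the mean slope of $g$ drops by at most $CmS^{-1/7}$ from the first to the second. These errors are summable over dyadic scales.

\begin{lemma}[Ejection is irreversible]\label{lem:persist}
For every $\delta>0$ there are $T,c>0$ with the following property. If $t_1\geq T$ and $\Psi(t_1,0)-\Psi(0,0)\geq4\delta t_1$, then $\|\p_t\phi(t)\|_{L^2}^2\geq c$ for all $t\geq2t_1$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:convex} with $v=0$ and $m=E_0$. Fix $(t,x)$ and $S'\geq S\geq S_0$. By a dyadic summation, the mean slope of $\Psi(\cdot,x)$ on $[t,t+S']$ is at least that on $[t,t+S]$ minus $CS^{-1/7}$. The symmetric statement holds to the left of $t$. Hence, for any two adjacent intervals of lengths at least $S$, the slope drops by at most $CS^{-1/7}$.

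Fix $S$ so that this is at most $\delta/2$. Let $R:=E_0S/\delta$ and $T:=\max(S,E_0R/\delta)$. For $|x|\leq R$, the slope on $[0,t_1]$ is at least $3\delta$. Passing through $[t_1,t]$, we see that the slope on $[t,t+S]$ is at least $2\delta$.

Let $Q(t)$ be the mean of $\p_t\Psi(t,\cdot)$ over $[-R,R]$. Since $\p_t^2\Psi=\spp$, we have $|Q'|\leq E_0/R$, and so $Q(t)\geq\delta$. Finally, $|Q(t)|\leq\|\p_t\phi(t)\|_{L^2}\sqrt{2E_0}$.
\end{proof}

\section{Tails of a cluster which ejects no energy}\label{sec:tail}

In this section $\phi$ is a kink $n$-cluster such that
\begin{equation}\label{eq:noej}
\liminf_{t\to-\infty}E_+(t,v|t|)=0\qquad\text{for every }v>0.
\end{equation}
The function $u=\phi-(-1)^n$ solves $(\Box+1)u=-N(u)$, where $N(u)=O(u^2)$ is analytic near $0$.

\subsection{Exponential decay}

\begin{proposition}\label{prop:decay}
For all $\theta\in(0,1)$ and $\eta>0$,
\begin{equation}\label{eq:decay}
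\|e^{\theta x}(u,u_t,u_x)(t)\|_{L^2(x>0)}\lesssim e^{\eta|t|}\qquad\text{for all }t\in\R.
\end{equation}
\end{proposition}

We need a propagation estimate for the free flow. Let $D=-i\p_x$, and let $b(k)$ be either $\la k\ra^{-1}$ or $ik\la k\ra^{-1}$.

\begin{lemma}\label{lem:prop}
Let $0\leq V<V'\leq\frac12$, $\eps:=V'-V$ and $l>0$. There are Fourier multipliers $m_\pm\geq0$ with $m_-+m_+=1$ such that, for all $\tau\geq0$, the operators
\[
\mathbf 1_{x>V'\tau+l}\,(bm_-)(D)e^{-i\tau\la D\ra}\,\mathbf 1_{x<0},\qquad\mathbf 1_{x>-V\tau+l}\,(bm_+)(D)e^{i\tau\la D\ra}\,\mathbf 1_{x<0}
\]
have norm at most $Ce^{-c\eps l}$ on $L^2$. The constants are absolute.
\end{lemma}

\begin{proof}
Define $k_*$ by $k_*/\la k_*\ra=(V+V')/2$. Let $d=c\eps$, with $c$ small. In the strip $0\leq\Im k\leq d/2$ we have $\Im\la k\ra\leq V'\Im k$ if $\Re k\leq k_*+d$, and $\Im\la k\ra\geq V\Im k$ if $\Re k\geq k_*-d$.

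Let $m_-$ be the convolution of $\mathbf 1_{k<k_*}$ with the Gaussian of variance $d/l$. It is entire. In the strip, $|m_-(k)|\leq e^{dl/8}m_-(\Re k)$. For real $k\geq k_*+d$ we have $m_-(k)\leq e^{-dl/2}$, so these frequencies can be discarded.

Let $f$ be supported in $x<0$, so that $\hat f$ is holomorphic in the upper half-plane. In the integral of $e^{ikx-i\tau\la k\ra}bm_-\hat f$ over $(-\infty,k_*+d)$, we move the path to $\Im k=d/2$. By Plancherel's theorem, the horizontal part contributes $O(e^{dl/8-dl/2}\|f\|_{L^2})$ to the norm in $L^2(x>V'\tau+l)$. On the vertical part $k=k_*+d+iy$, the integrand is bounded by
\[
Ce^{-3dl/8}e^{-y(x-V'\tau)}|\hat f(k_*+d+iy)|.
\]
Two applications of the boundedness of the Laplace transform on $L^2(0,\infty)$ give the required bound. The second operator is treated in the same way on $(k_*-d,\infty)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
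For $t\geq0$ the estimate follows from Proposition~\ref{prop:holo}. We reverse time, so that \eqref{eq:noej} concerns $t\to+\infty$, and consider $t\geq0$ from now on.

\smallskip\noindent\textbf{Step 1.} (Decay faster than any power.)
We claim that, for all $a\geq0$ and $v>0$,
\begin{equation}\label{eq:poly}
E_+(t,x)\lesssim\la x\ra^{-a}\qquad\text{for }x\geq vt.
\end{equation}
This is clear for $a=0$. For $x\geq2t$ it follows from \eqref{eq:data} and finite speed. We assume it for some $a$ and all $v$, and prove it for $a+\frac17$.

Normalize $\Psi(t,x)=\int_x^\infty E_+(t,y)\ud y$. Then $\Psi(t,t)\lesssim1$, so \eqref{eq:noej} gives $\liminf_{t\to\infty}\Psi(t,vt)/t=0$. Fix a small $v$, take $t_1$ large, and let $g(t):=\Psi(t,vt_1+vt)$. Then $\liminf g(t)/t=0$ as well.

Given $t\geq2t_1$, cut $[0,t]$ into $[0,t_1]$ and intervals whose endpoints have ratios between $2$ and $4$. By \eqref{eq:poly}, Lemma~\ref{lem:convex} applies to the union of any two consecutive intervals, with $m\lesssim t_1^{-a}$. So each slope of $g$ is at least the first one minus $Ct_1^{-a-1/7}$. Letting $t\to\infty$, we find that the first slope is at most $Ct_1^{-a-1/7}$.

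Since $g(0)$ is exponentially small, $\Psi(t_1,2vt_1)\lesssim t_1^{6/7-a}$. Therefore $E_+(t_1,3vt_1)\lesssim t_1^{-a-1/7}$, which proves the claim.

\smallskip\noindent\textbf{Step 2.} (Some exponential rate.)
Fix $v<\frac14$. Let $w$ be $u$ multiplied by a smooth function of $x-vt$ which vanishes for $x-vt\leq L_0$ and equals $1$ for $x-vt\geq L_0+1$, where $L_0$ is large. Set
\[
F:=(\Box+1)w,\qquad Z:=(\p_t-i\la D\ra)w.
\]
By Step 1, $\|Z(t)\|_{L^2}$ and $\|F(t)\|_{L^2}$ decay faster than any power. Hence there are two Duhamel formulas:
\begin{equation}\label{eq:duh}
Z(t)=e^{-it\la D\ra}Z(0)+\int_0^te^{-i(t-s)\la D\ra}F(s)\ud s=-\int_t^\infty e^{-i(t-s)\la D\ra}F(s)\ud s.
\end{equation}
The functions $w$ and $w_x$ are of the form $-\Im b(D)Z$.

For $V\geq v$ and $L\geq L_0+1$, define
\[
\omega(V,L):=\sup_{t\geq0}\|w(t)\|_{H^1(x>Vt+L)}.
\]
In this region $F=-N(w)$, so $\int_0^\infty\|F(s)\|_{L^2(x>Vs+L)}\ud s\lesssim\omega(V,L)^{3/2}$. By \eqref{eq:data}, $\|Z(0)\|_{L^2(x>L)}\lesssim e^{-L/2}$. We use the first formula in \eqref{eq:duh} for $m_-(D)Z$ and the second for $m_+(D)Z$. Applying Lemma~\ref{lem:prop} to the remaining parts of $Z(0)$ and $F$, we get
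\begin{equation}\label{eq:iter}
\omega(V+\eps,L+l)\leq C\big(\omega(V,L)^{3/2}+e^{-L/2}+e^{-c\eps l}\big)\qquad\text{if }V+\eps\leq\tfrac12 .
\end{equation}

Let $\rho=\frac{11}{10}$ and $L=A\rho^{2J}$. Starting from $(v,L)$, apply \eqref{eq:iter} successively with
\[
\eps_j=\frac v{11}\rho^{j-J},\qquad l_j=L\rho^{j-J},\qquad j=1,\dots,J.
\]
Note that $\eps_jl_j=\frac v{11}A\rho^{2j}$ and $\rho^2<\frac32$. Choose $B$ large, and then $A$ large. We have $\omega(v,L)\leq e^{-B}$ by Step 1. By induction, the $j$th value of $\omega$ is at most $\exp(-B\rho^{2j})$. Thus $\omega(2v,12L)\leq e^{-BL/A}$ for every $J$.

Put $V:=2v$. We have shown that, for some $\alpha>0$,
\begin{equation}\label{eq:alpha}
\sup_{t\geq0}\|e^{\alpha(x-Vt)}w(t)\|_{H^1}<\infty .
\end{equation}

\smallskip\noindent\textbf{Step 3.} (All rates below $1$.)
Assume \eqref{eq:alpha}, and let $\alpha'<\alpha_1:=\min(\frac32\alpha,1)$. By the quadratic structure of $F$ and Step 1,
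\begin{equation}\label{eq:Fw}
\int_0^\infty\|e^{\alpha'(x-Vs)}F(s)\|_{L^1\cap L^2}\ud s<\infty ,
\end{equation}
and the same holds for all smaller non-negative rates. So the function
\[
\hat Z(0,k)+\int_0^\infty e^{is\la k\ra}\hat F(s,k)\ud s
\]
is holomorphic in the region $0<\Im k<\alpha_1$, $\Im\la k\ra>V\Im k$, and continuous up to the real axis. If $k=\sinh\zeta$, the last condition reads $\tanh\Re\zeta>V$. Hence the region is connected and its boundary contains a real half-line. The function vanishes on this half-line by \eqref{eq:duh}, so it vanishes identically.

On the line $\Im k=\alpha'$, we may therefore use the second formula in \eqref{eq:duh} where $\Im\la k\ra>V\alpha'$, and the first one elsewhere. In both cases $|e^{-i(t-s)\la k\ra}|\leq e^{\alpha'V(t-s)}$. By Plancherel's theorem, \eqref{eq:data} and \eqref{eq:Fw}, the function $e^{\alpha'(x-Vt)}Z(t)$ is bounded in $L^2$.

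This gives \eqref{eq:alpha} with $\alpha'$ in place of $\alpha$, together with the corresponding bound for $w_t$. Finitely many repetitions reach any $\theta<1$. Since $v$ is arbitrarily small, \eqref{eq:decay} follows.
\end{proof}

\subsection{The tail is polynomial}

\begin{proposition}\label{prop:tail}
There is a formal solution of \eqref{eq:csf},
\begin{equation}\label{eq:tail}
(-1)^n+\sum_{m\geq1}P_m(t,x)e^{-mx},
\end{equation}
in which the $P_m$ are polynomials and $P_1\neq0$. If $d:=\deg_tP_1$, the coefficient of $t^d$ in $P_1$ is constant and $\deg_tP_m\leq md$. There is $C$ such that, for every $K$, sufficiently long partial sums approximate $\phi$ and its gradient up to $O(t^{-K})$, for $x\geq C\log t$ and $t\to\infty$.
\end{proposition}

\begin{proof}
We regard $x$ as the evolution variable. The fundamental solution of $\p_x^2-\p_t^2-1$ is $\frac12I_0(\sqrt{x^2-t^2})\mathbf 1_{|t|<x}$, where $I_0$ is the modified Bessel function. For fixed $x>0$, this kernel and its $x$-derivative are positive measures in $t$, of masses $\sinh x$ and $\cosh x$. Define
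\[
\cS F(t,x):=\frac12\int_0^\infty\!\!\int_{-y}^yI_0\big(\sqrt{y^2-s^2}\big)F(t+s,x+y)\ud s\ud y .
\]
By \eqref{eq:decay} with $\theta$ close to $1$, we can write
\begin{equation}\label{eq:inteq}
u=\ul+\cS N(u)\qquad\text{on }\R\times[0,\infty),
\end{equation}
where $(\Box+1)\ul=0$ and $\ul$ also satisfies \eqref{eq:decay}.

\smallskip\noindent\textbf{Step 1.} (The linear tail has exponential type zero.)
For $\pm\Re\lambda>0$, let $\tilde u(\lambda,x):=\int_0^{\pm\infty}e^{-\lambda t}\ul(t,x)\ud t$. With $k^2=1+\lambda^2$, both transforms solve
\[
(k^2-\p_x^2)\tilde u=f(\lambda,x):=\lambda\ul(0,x)+\p_t\ul(0,x),
\]
and they decay in $x$ at every rate $\theta<1$. When $|\Re k|<1$, this forces
\[
\tilde u(\lambda,x)=-\int_x^\infty\frac{\sinh k(y-x)}kf(\lambda,y)\ud y .
\]
The right side is holomorphic in a neighborhood of $i\R\setminus\{0\}$. It is bounded for large $\lambda$ with $|\Re\lambda|\leq\frac12$. Hence $\tilde u$ extends holomorphically to $\C\setminus\{0\}$ and vanishes at infinity.

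For small $\lambda$, choose the root $k$ close to $1$. Then $\tilde u$ is the sum of $(2k)^{-1}\int_0^\infty e^{-k|x-y|}f\ud y$, which is holomorphic at $0$, and a term $c(\lambda)e^{-kx}$. Inverting the Laplace transform, we get
\begin{equation}\label{eq:P}
P(t,x):=e^x\ul(t,x)=\frac1{2\pi i}\oint e^{\lambda t-(k-1)x}c(\lambda)\ud\lambda ,
\end{equation}
where the integral is over an arbitrarily small circle around $0$. So $P$ is entire, and $|P(t,x)|\leq C_\eps e^{\eps(|t|+|x|)}$ for all $\eps>0$.

\smallskip\noindent\textbf{Step 2.} (Comparison at complex times.)
Fix $\eta=\frac1{100}$ and $\theta=1-\eta$. For $t\in\C$, set
\[
p(t):=\sup_{x\geq0}|P(t,x)|e^{-\eta x},\qquad\fm(t):=1+\sup_{t'\in\C}p(t')e^{-\eta|t'-t|}.
\]
The function $\log\fm$ is $\eta$-Lipschitz and is $o(|t|)$. We have $|\ul|\lesssim\fm(t)e^{-\theta\Re x}$ for real $x\geq0$. This bound extends to $|\Im x|<1$, by $\p_x^{2j}\ul=(\p_t^2+1)^j\ul$ and Cauchy's inequalities in $t$.

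For large $C_1$, the domain
\[
\Omega:=\{(t,x)\in\C^2:\Re x>3\log\fm(t)+C_1,\ |\Im x|<1\}
\]
contains the cones of integration in $\cS$ issued from its points. Picard iteration in \eqref{eq:inteq} converges on $\Omega$. It gives a holomorphic extension of $u$ such that
\begin{equation}\label{eq:close}
|u|\lesssim\fm(t)e^{-\theta\Re x},\qquad|u-\ul|\lesssim\fm(t)^2e^{-2\theta\Re x}.
\end{equation}
This extension agrees with that of Proposition~\ref{prop:holo}, because their common domain is connected and contains real points.

Let $\Sigma'$ be the set of large $t$ with $|\arg t|\leq\frac\pi2+\frac\beta4$. For $t\in\Sigma'$ put $x_1:=4\log\fm(t)+C_2\log|t|$, with $C_2$ large. Then $x_1=o(|t|)$, so the points $(t+s,x)$ with $s\in[-x_1,x_1]$ and $x\geq x_1-1$ lie in both domains. At these points, \eqref{eq:close} and Proposition~\ref{prop:holo} give
\[
|\ul(t+s,x)|\lesssim|t|^Ce^{-\theta x}+\fm(t)^2e^{2\eta x_1-2\theta x}\lesssim|t|^Ce^{-\theta x}.
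\]
By Cauchy's inequality, the same bound holds for $\p_x\ul$. Solving the linear equation from $x_1$ down to $x\in[0,x_1]$ costs a factor $e^{x_1-x}$. We conclude that
\[
p(t)\lesssim|t|^Ce^{\eta x_1}\leq|t|^{C'}\fm(t)^{1/2}\qquad\text{for }t\in\Sigma'.
\]

Now let $\Re t\geq0$. If $t'\notin\Sigma'$, then $|t'-t|\geq c|t'|-C$. Since $p$ grows subexponentially, such points contribute $O(1)$ to the supremum defining $\fm(t)$. For $t'\in\Sigma'$ we use the last estimate and the Lipschitz property. This gives $\fm(t)\lesssim\la t\ra^{C'}\fm(t)^{1/2}$, so $\fm$ grows at most polynomially on the right half-plane.

\smallskip\noindent\textbf{Step 3.} (Conclusion.)
By the Phragm\'en--Lindel\"of principle, an entire function of exponential type zero which is polynomially bounded on a line is a polynomial. So $P(\cdot,0)$ is a polynomial, and $c$ has at most a pole at $0$. By \eqref{eq:P}, $P_1:=P$ is a polynomial in $(t,x)$. Since $P_{tt}+2P_x-P_{xx}=0$, its leading coefficient in $t$ is constant. If $P$ were zero, $u$ would vanish for large $x$. Uniqueness for the evolution in $x$ would then make $\phi$ constant, which is false.

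For $m\geq2$, the operator $\cS$ preserves the products of $e^{-mx}$ by polynomials and does not raise the degree in $t$. It also preserves the bound $O((\fm(t)e^{-\theta x})^m)$. Successive substitution in \eqref{eq:inteq} therefore gives \eqref{eq:tail}, with remainder $O((\fm(t)e^{-\theta x})^{m+1})$ after $m$ terms.
\end{proof}

\section{The logarithmic obstruction}\label{sec:log}

\begin{proposition}\label{prop:log}
Assume \eqref{eq:N}, and let $n\geq2$. The conclusion of Proposition~\ref{prop:tail} cannot hold both for a kink $n$-cluster $\phi$ and for its reflection $(-1)^n\phi(t,-x)$.
\end{proposition}

We argue by contradiction, and assume throughout this section that it holds for both. We write $\ell:=\log t$ and $\xi_j:=x-z_j\ell$.

\subsection{Matched expansions}
An \emph{inner series} at the $j$th kink is a formal sum
\[
\Phi=\sum_{k\geq0}t^{-k}f_k(\xi_j,\ell),
\]
in which each $f_k$ is a polynomial in $\ell$ with smooth coefficients, and $f_0=(-1)^jH(\xi_j-c_j)$ for a constant $c_j$. It is a formal solution of \eqref{eq:csf} if
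\begin{equation}\label{eq:hier}
Lf_k=R_k\quad(k\geq1),\qquad L:=-\p_\xi^2+U''(f_0),
\end{equation}
where $R_k$ is obtained from $f_0,\dots,f_{k-1}$ by expanding the equation. The time derivatives involve only $f_{k-2}$, and $R_1=0$. We always require $f_1\in\R[\ell]f_0'$.

Between two kinks we use the algebra $\cG_j$, $0\leq j\leq n$, of formal sums
\[
\sum_{k\geq0,\ k+2m\geq0}p_{k,m}(x,\ell)\,t^{-k}e^{-m\xi_j},
\]
where $k,m$ are integers and the $p_{k,m}$ are polynomials. Since $t^{-k}e^{-m\xi_j}=t^{-(k+2m)}e^{-m\xi_{j+1}}$, this definition is symmetric between the two adjacent kinks. We call $k+m$ the \emph{degree} of a term. It is its order in $t^{-1}$ at the midpoint $x=(z_j+1)\ell$.

In the variable $e^{\mp\xi}$, the operator $L$ has a regular singular point at $\xi=\pm\infty$, with exponents $1$ and $-1$. By induction, each $f_k$ has at each end a convergent expansion $\sum_{m\geq-k/2}p_{k,m}(\xi,\ell)e^{-m|\xi|}$, with polynomials of bounded degree. Thus an inner solution has a \emph{right end} in $\cG_j$ and a \emph{left end} in $\cG_{j-1}$, and both are formal solutions.

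Conversely, a formal solution in $\cG_j$ whose terms with $k=0$ form the expansion of $f_0$ is the right end of exactly one inner solution. Indeed, at each order the true solutions and the formal solutions of \eqref{eq:hier} are two-dimensional affine spaces, which correspond bijectively. The same holds for left ends, and for the linearized equation.

\begin{lemma}\label{lem:match}
There are inner solutions $\Phi_1,\dots,\Phi_n$ and series $G_j\in\cG_j$ such that $\Phi_j$ has right end $G_j$ and left end $G_{j-1}$. The coefficients of $G_0$ and $G_n$ do not depend on $\ell$, and these two series contain no exponential which grows away from the cluster. The part of $G_j$ of degree at most one is $(-1)^j+\alpha_je^{-x}+\beta_je^x$, where $\alpha_0=\beta_n=0$ and
\begin{equation}\label{eq:ab}
\alpha_j=\mathrm{const}\cdot t^{z_j},\qquad\beta_j=\mathrm{const}\cdot t^{-z_{j+1}},\qquad2\alpha_j\beta_j=M\sigma_jt^{-2}.
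\end{equation}
\end{lemma}

\begin{proof}
We use the following comparison principle. Suppose that a bounded function solves \eqref{eq:csf} up to $O(t^{-K})$ on $z\ell-R\leq x\leq2C\ell$, and agrees with $\phi$ up to $O(t^{-K})$ in $C^1$ for $x\geq C\ell$. Then it agrees with $\phi$ up to $O(t^{-K+C'})$ on the whole region, with $C'$ independent of $K$. This is Gronwall's inequality for the evolution in $x$ over a distance $O(\log t)$.

Let $G_n$ be the series \eqref{eq:tail}, and order it by powers of $t^{-1}$ at fixed $\xi=x-d\ell$. Its leading part is the expansion of a non-constant static solution $f_0$ on a half-line $\xi\geq\xi_0$, and the other terms define solutions of \eqref{eq:hier} there. By comparison, $\phi(t,d\ell+\xi)\to f_0(\xi)$ uniformly on this half-line. Theorem~\ref{thm:JL}\,(i) then shows that $a_n(t)-d\ell$ has a limit $c_n$ and that $f_0=(-1)^nH(\cdot-c_n)$. By Proposition~\ref{prop:holo}, $d=z_n$. This defines $\Phi_n$. Moreover, each $a_j(t)-z_j\ell$ has a limit $c_j$.

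Suppose that $\Phi_n,\dots,\Phi_{j+1}$ have been constructed, with $j\geq1$, and let $G_j$ be the left end of $\Phi_{j+1}$. For $|\xi|\leq\ell+O(1)$, the $k$th term of an inner series is $O(t^{-k/2})$ up to logarithms. We truncate the inner series at a high order and glue them at the midpoints, where they agree to a high degree. The comparison principle shows that $G_j$ is the asymptotic expansion of $\phi$ for $x=(z_j+1)\ell+O(1)$. In this region, Theorem~\ref{thm:JL}\,(i) gives
\[
\phi=(-1)^j\big(1-\kappa e^{c_j-\xi_j}-\kappa e^{\xi_{j+1}-c_{j+1}}\big)+o(t^{-1}),
\]
which proves \eqref{eq:ab}.

The terms of $G_j$ with $k=0$ form a formal static solution in non-negative powers of $e^{-\xi_j}$. Such a solution is determined by its first two coefficients, so it is the expansion of $(-1)^jH(\xi_j-c_j)$. This defines $\Phi_j$.

Finally, $\Phi_1$ is the asymptotic expansion of $\phi$ for bounded $\xi_1$. It therefore coincides with the inner series obtained from the left tail. Its left end $G_0$ is that tail.
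\end{proof}

\subsection{Linearized solutions}
Let $Y=\sum t^{-k}y_k(\xi_j,\ell)$ be a formal solution of the equation linearized at $\Phi_j$, and suppose that its right end belongs to $t^{-r}\cG_j$. Then $y_k=0$ for $k<r$, and $y_r$ is a solution of $Ly_r=0$ which does not grow at $+\infty$. Hence
\[
y_r=-sf_0',\qquad s\in\R[\ell].
\]
We call $s$ the \emph{shift} of $Y$. Similarly, $y_{r+1}+sf_1'$ is a multiple of $f_0'$. So $y_r$ and $y_{r+1}$ decay at both ends, and by induction on $k$ the left end of $Y$ belongs to $t^{-r}\cG_{j-1}$.

Let $\spp[Y]$ and $\sq[Y]$ be the linearized pressure and momentum density. For a linearized solution in $t^{-r}\cG_j$, we write the term of $\spp[Y]$ with $k=r+2$ and $m=0$ as $-M\pi t^{-r-2}$, and call $\pi$ its \emph{tension}.

The lowest-degree part of such a solution is $t^{-r}(Ae^{-x}\alpha_j+Be^x\beta_j)$, with $A,B\in\R[\ell]$. When $j\in\{0,n\}$, we assume here that no growing exponential is present. To lowest degree, the pressure of $\alpha e^{-x}+\beta e^x$ is $-2\alpha\beta$. Thus \eqref{eq:ab} gives
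\begin{equation}\label{eq:tension}
\pi=\sigma_j(A+B).
\end{equation}

\begin{lemma}\label{lem:newton}
Let the superscripts $+$ and $-$ refer to the right and left ends of $Y$. Then
\[
A^+=s,\qquad B^-=-s,\qquad\pi^+-\pi^-=(r-\p_\ell)(r+1-\p_\ell)s .
\]
\end{lemma}

\begin{proof}
The first two identities follow from the asymptotics of $-sf_0'$. The leading part of $\sq[Y]$ is
\[
\p_t(st^{-r})(f_0')^2-2z_jst^{-r-1}f_0'f_0'',
\]
and its integral in $\xi$ is $M\p_t(st^{-r})$. It remains to integrate the identity $\p_x\spp[Y]=-\p_t\sq[Y]$ at order $t^{-r-2}$.
\end{proof}

We now introduce two derivations of $\cG_j$, which act only on the polynomials $p_{k,m}(x,\ell)$:
\[
\DD:\ p\mapsto\p_\ell p,\qquad\EE:\ p\mapsto\p_xp .
\]
Both commute with the full derivatives $\p_t$ and $\p_x$. Hence $\DD G_j$ and $\EE G_j$ solve the linearized equation. By Lemma~\ref{lem:match},
\begin{equation}\label{eq:ends}
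\DD G_0=0,\qquad\DD G_n=0 .
\end{equation}
Differentiating the coefficients of $\Phi_j$ in $\ell$, at fixed $\xi_j$, gives an inner linearized solution $\dot\Phi_j$. Since $x=\xi_j+z_j\ell$,
\begin{equation}\label{eq:dot}
\text{the ends of $\dot\Phi_j$ are}\quad(\DD+z_j\EE)G_j\quad\text{and}\quad(\DD+z_j\EE)G_{j-1}.
\end{equation}

We will use the identities
\begin{equation}\label{eq:sigma}
\sigma_{j-1}-\sigma_j=z_j,\qquad\sigma_{j-1}+\sigma_j=\tfrac12(n^2-1-z_j^2).
\end{equation}
Set $\nu:=(3n^2-7)/5>0$ and $w_j:=z_j^3-\nu z_j$. A direct computation gives
\begin{equation}\label{eq:eig}
\cU z=2z,\qquad\cU w=12w,\qquad w_n=\tfrac25(n-1)(n-2)(n-3)\geq0 .
\end{equation}
On vectors which are odd under $j\mapsto n+1-j$, the eigenvalues of $\cU$ are among $2,12,30,\dots$. In particular, $6-\cU$ and $20-\cU$ are invertible on such vectors.

\subsection{The case $\Lambda M\neq1$}
Let $\mu:=\Lambda M-1$. We take $r=2$. The expansions of $f_0$ and $f_1$ contain no powers of $\xi$, so $\EE G_j\in t^{-2}\cG_j$. We first compute the coefficients $A,B$ of this linearized solution.

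Write $U'((-1)^j+u)=u+N_2u^2+N_3u^3+\dots$, so that $\frac{10}3N_2^2-3N_3=4\Lambda$. Up to multiples of $e^{\pm x}$, the part of $G_j$ of degree two is
\[
\tfrac13N_2\big(\alpha_j^2e^{-2x}+\beta_j^2e^{2x}\big)-2N_2\alpha_j\beta_j .
\]
In degree three, the resonant terms of the equation produce
\[
-\tfrac12\big(\alpha_j''-4\Lambda\alpha_j^2\beta_j\big)xe^{-x}+\tfrac12\big(\beta_j''-4\Lambda\alpha_j\beta_j^2\big)xe^x.
\]
Put $\omega_j:=\sigma_j-\frac12z_j(z_j-1)$. By \eqref{eq:ab} and \eqref{eq:sigma}, the coefficients and the tension of $\EE G_j$ are
\[
A_j^\EE=\omega_j+\mu\sigma_j,\qquad B_j^\EE=-\omega_{j+1}-\mu\sigma_j,\qquad\pi_j^\EE=3\sigma_j(z_j+1).
\]
In particular, $\pi_j^\EE-\pi_{j-1}^\EE=6\omega_j$.

By \eqref{eq:ends}, \eqref{eq:dot} and descending induction, $\DD G_j\in t^{-2}\cG_j$ for all $j$. Let $A_j,B_j,\pi_j$ be its coefficients and its tension, and write the shift of $\dot\Phi_j$ as $d_j+z_j\omega_j$. Lemma~\ref{lem:newton} and \eqref{eq:dot} give
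\[
A_j=d_j-\mu z_j\sigma_j,\qquad B_{j-1}=-d_j+\mu z_j\sigma_{j-1},\qquad(2-\p_\ell)(3-\p_\ell)d_j=\pi_j-\pi_{j-1}.
\]
By \eqref{eq:tension}, $\pi_j=\sigma_j(d_j-d_{j+1}+2\mu\sigma_j)$. By \eqref{eq:ends}, $d_1=d_n=0$.

These relations determine $d_{j-1}$ from $d_j$ and $d_{j+1}$, so no $d_j$ depends on $\ell$. Using \eqref{eq:sigma}, we obtain
\[
\big((6-\cU)d\big)_j=2\mu(\sigma_j^2-\sigma_{j-1}^2)=\mu\Big(w_j-\frac25(n^2+1)z_j\Big).
\]
We solve for the odd part of $d$ with \eqref{eq:eig}, and find
\[
0=\frac{d_n-d_1}2=-\mu\Big(\frac{w_n}6+\frac{(n^2+1)(n-1)}{10}\Big).
\]
This is impossible if $\mu\neq0$.

\subsection{The $\phi^4$ model}
Now $f_0=\pm\tanh((\xi-c_j)/2)$, with poles at the points $c_j+i\pi(2m+1)$, $m\in\mathbb Z$. By \eqref{eq:hier}, each $f_k$ continues analytically along every path which avoids these poles.

\begin{lemma}\label{lem:residue}
The functions $f_1,\dots,f_5$ are meromorphic in $\C$. So is the derivative of the Wronskian $\mathcal W:=f_0'f_6'-f_0''f_6$, and its residue at every pole equals $-\frac{160}9z_j^2$.
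\end{lemma}

\begin{proof}
By the symmetry $\phi\mapsto-\phi$, we may take the sign $+$.

\smallskip\noindent\textbf{Step 1.} (Laurent series along a curve.)
Given a curve $x=\psi(t)$, let $\tau$ be its proper time and $\rho$ the distance along its Lorentz normals. Its curvature is $K=\psi''(1-\psi'^2)^{-3/2}$. With $J=1+K\rho$, we have
\[
\Box=(J^{-1}\p_\tau)^2-\p_\rho^2-KJ^{-1}\p_\rho .
\]
We insert $\phi^\sharp=2\rho^{-1}+\sum_{i\geq0}b_i(\tau)\rho^i$ into $\Box\phi+\frac12(\phi^3-\phi)$, and denote $\p_\tau$ by a dot. The terms in $\rho^{-3}$ cancel. The terms in $\rho^{-2}$, $\rho^{-1}$ and $\rho^0$ vanish if
\[
b_0=-\frac K3,\qquad b_1=\frac16+\frac{5K^2}{18},\qquad b_2=\frac{K+\ddot K}{12}-\frac{31K^3}{108}.
\]
The coefficient $b_3$ drops out of the term in $\rho$, which has coefficient
\begin{align*}
\mathcal O&=\ddot b_1-2K\ddot b_0-\dot K\dot b_0-2Kb_2+K^2b_1-2K^4+6b_0b_2+3b_1^2+\tfrac32b_0^2b_1-\tfrac12b_1\\
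&=\tfrac49\p_\tau^2(K^2)-\tfrac8{27}K^4 .
\end{align*}
For $i\geq4$, the coefficient $b_i$ enters the term in $\rho^{i-2}$ with the factor $-(i-3)(i+2)\neq0$, and we choose it so that this term vanishes. For arbitrary $\psi$ and $b_3$, we have obtained a formal Laurent series such that
\begin{equation}\label{eq:defect}
\Box\phi^\sharp+U'(\phi^\sharp)=\mathcal O\rho .
\end{equation}
Since $\rho=(1-\psi'(t)^2)^{-1/2}(x-\psi(t))+O((x-\psi(t))^2)$, it can be rewritten as a Laurent series in $x-\psi(t)$ with coefficients depending on $t$.

\smallskip\noindent\textbf{Step 2.} (Comparison with $\Phi_j$.)
These identities are algebraic in $(1-\psi'^2)^{-1/2}$ and in the derivatives of $\psi$ and $b_3$. They remain valid for formal series
\[
\psi\in z_j\ell+\xi_*+t^{-1}\C[\ell][[t^{-1}]],\qquad b_3\in\C[\ell][[t^{-1}]],
\]
where $\xi_*$ is a pole of $f_0$. In that case $K=-z_jt^{-2}+\dots$, so
\[
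\mathcal O=\tfrac{80}9z_j^2t^{-6}+\dots .
\]

Expand $\phi^\sharp=\sum t^{-k}f_k^\sharp$, where the $f_k^\sharp$ are Laurent series in $\xi-\xi_*$. Choose the leading coefficient of $b_3$ so that $f_0^\sharp=f_0$. For $k\geq1$, changing the coefficients of $t^{-k}$ in $\psi$ and $b_3$ leaves the earlier terms unchanged. It adds to $f_k^\sharp$ an arbitrary combination of the two solutions of $Ly=0$, which have orders $-2$ and $3$ at $\xi_*$.

By \eqref{eq:defect}, the $f_k^\sharp$ satisfy \eqref{eq:hier} for $k\leq5$. They converge, since $\xi_*$ is a regular singular point. Given any branch of $\Phi_j$ near $\xi_*$, we can therefore arrange successively that $f_k^\sharp=f_k$ for $k\leq5$. So these functions have no branching.

At the next order, $Lf_6=Lf_6^\sharp-\frac{80}9z_j^2(\xi-\xi_*)$. Hence
\[
\mathcal W'=-f_0'Lf_6=\big(f_0'(f_6^\sharp)'-f_0''f_6^\sharp\big)'+\tfrac{80}9z_j^2(\xi-\xi_*)f_0' .
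\]
The first term has no residue, and $f_0'=-2(\xi-\xi_*)^{-2}+O(1)$.
\end{proof}

Let $W_j^+$ be the inner linearized solution with right end $\EE G_j$, and let $W_j^-$ be the one with left end $\EE G_{j-1}$.

\begin{lemma}\label{lem:mismatch}
We have $W_j^+-W_j^-=t^{-6}y+\dots$, where $Ly=0$ and $f_0'y'-f_0''y=-\frac{160}9z_j^2$.
\end{lemma}

\begin{proof}
Let $\mathsf T$ be the translation $\xi\mapsto\xi+2\pi i$. Near each end, $f_k$ is a polynomial in $\xi$ with $2\pi i$-periodic coefficients. On such functions $\mathsf T=\exp(2\pi i\EE)$. Therefore
\[
\EE=\frac1{2\pi i}\sum_{q\geq1}\frac{(-1)^{q-1}}q(\mathsf T-1)^q,
\]
and the sum is finite. For a meromorphic function, this operation commutes with continuation from one end to the other. So $W_j^+$ and $W_j^-$ agree through the order $t^{-5}$.

At the order $t^{-6}$, the operator $\EE$ commutes with taking the Wronskian against the periodic function $f_0'$. Continue $(\mathsf T-1)\mathcal W$ from the right end along the real axis. The result exceeds the corresponding expression at the left end by the integral of $\mathcal W'$ around the one pole with $0<\Im\xi<2\pi$. For $q\geq2$, $(\mathsf T-1)^q\mathcal W$ has no such jump, because all the residues are equal. The jump of $\EE\mathcal W$ is thus the residue computed in Lemma~\ref{lem:residue}.
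\end{proof}

We can now finish the proof of Proposition~\ref{prop:log}. We take $r=4$, and set $Y_j^\pm:=\dot\Phi_j-z_jW_j^\pm$. By \eqref{eq:dot}, the right end of $Y_j^+$ is $\DD G_j$ and the left end of $Y_j^-$ is $\DD G_{j-1}$.

By Lemma~\ref{lem:mismatch}, the difference $Y_j^--Y_j^+$ begins with $z_jt^{-6}y$. The function $y$ grows at most like $e^{|\xi|}$, so the ends of this difference belong to $t^{-4}\cG_j$ and $t^{-4}\cG_{j-1}$. Its shift is zero, and its linearized pressure is $-\frac{160}9z_j^3t^{-6}+\dots$.

By \eqref{eq:ends} and descending induction, $\DD G_j\in t^{-4}\cG_j$ for all $j$. Let $d_j$ be the common shift of $Y_j^+$ and $Y_j^-$. The tension of $\DD G_j$ is $\pi_j=\sigma_j(d_j-d_{j+1})$, and $d_1=d_n=0$ by \eqref{eq:ends}. Since $M=\frac23$, Lemma~\ref{lem:newton} gives
\[
(4-\p_\ell)(5-\p_\ell)d_j=\pi_j-\pi_{j-1}+\tfrac{80}3z_j^3 .
\]
As before, the $d_j$ do not depend on $\ell$. So $(20-\cU)d=\frac{80}3(w+\nu z)$, and \eqref{eq:eig} yields
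\[
0=\frac{d_n-d_1}2=\frac{80}3\Big(\frac{w_n}8+\frac{\nu(n-1)}{18}\Big)>0 .
\]
This contradiction proves Proposition~\ref{prop:log}. \qed

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:tail} and \ref{prop:log}, condition \eqref{eq:noej} fails for $\phi$ or for its reflection. Consider the two moments
\[
\Psi_\pm(t):=\int_{\pm x>0}|x|\,\se(t,x)\ud x,
\]
which are finite by \eqref{eq:data}. One of them is at least $c|t|$ for all sufficiently negative $t$. Their difference is constant, because the total momentum is zero. Hence there is $\delta>0$ such that
\begin{equation}\label{eq:moment}
\Psi_\pm(t)-\Psi_\pm(0)\geq5\delta|t|\qquad\text{for all sufficiently negative }t .
\end{equation}

The region $|x|>|t|$ contributes $O(1)$ to $\Psi_\pm$, by \eqref{eq:data} and finite speed. The region $|x|<v|t|$ contributes at most $nMv|t|$. Taking $v$ small, we find that each of the regions $\pm x>v|t|$ contains energy at least $\delta$.

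Finally, $\Psi_+(t)$ equals $\Psi(t,0)$ up to a constant. Lemma~\ref{lem:persist}, applied to $\phi(-t,x)$, bounds the kinetic energy from below for all sufficiently negative times. Since $E(\bs\phi)=nM$, this is \eqref{eq:loss}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onepass}]
Suppose that the bound on $E_p$ fails with $\delta=c=1/m$ and $T=m$, for every large $m$. We replace $t_1$ by the first time after $t_0$ at which $\bfd=\eta$, translate it to $0$, and reverse time. This produces solutions $\phi_m$ as in Theorem~\ref{thm:JL}\,(iii), and times $s_m\geq m$ with $E_p(\phi_m(-s_m))>nM-1/m$. Since $E(\bs\phi_m)\to nM$, we have
\begin{equation}\label{eq:kin}
\|\p_t\phi_m(-s_m)\|_{L^2}\to0 .
\end{equation}

At least one cluster $\phi$ in the decomposition of $\bs\phi_m(0)$ has two or more kinks, since otherwise $\bfd(\bs\phi_m(0))$ would tend to $0$. After translations in $x$, finite speed and the continuity of the flow show that $\bs\phi_m\to\pm\bs\phi$ in $H^1_{\rm loc}\times L^2_{\rm loc}$, uniformly on bounded time intervals.

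We claim that $\int_0^\infty\sq_m\ud x\to\int_0^\infty\sq\ud x$ uniformly on bounded time intervals, where $\sq_m$ and $\sq$ correspond to $\phi_m$ and $\phi$. Let $\zeta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The time derivative of $\int\zeta(x/R)\sq_m\ud x$ is $O(1/R)$. At $t=0$ this integral tends to $\int\zeta(x/R)\sq\ud x$, because every other cluster has zero momentum. Letting $m\to\infty$ and then $R\to\infty$ proves the claim.

Fix a large time $t_*$ such that \eqref{eq:moment} holds for $\phi$ at $t=-t_*$. By the claim,
\[
\Psi_m(-t_*,0)-\Psi_m(0,0)\geq4\delta t_*
\]
for large $m$, with the constant $\delta$ of \eqref{eq:moment}. Lemma~\ref{lem:persist} now bounds $\|\p_t\phi_m(t)\|_{L^2}$ from below for $t\leq-2t_*$, uniformly in $m$. This contradicts \eqref{eq:kin}, and proves the bound on $E_p$.

It remains to decrease $\delta$, keeping $c$ and $T$ fixed. If $\delta$ is small, $\bfd(\bs\phi(t))\leq\delta$ implies $E_p(\phi(t))>nM-c$, which is excluded for $t\geq t_1+T$. By the finite-time stability of multikinks \cite[Lemma 5.4]{JL}, it also implies $\bfd<\eta$ on $[t-T,t]$, which is excluded for $t_1\leq t\leq t_1+T$.
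\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dsg}]
The standing assumptions hold. We compute $\Lambda=\pi^2(1-6a)/8$, and the substitution $y=\sin(\pi\phi/2)$ gives
\[
\Lambda M=(1-6a)\int_0^1\sqrt{1+2a(1-y^2)}\ud y .
\]
If $a>0$, the integral is at most $1+\frac23a$, so $\Lambda M<1$. If $-\frac12<a<0$, it is at least $1+\frac43a$, so $\Lambda M\geq1+|a|(\frac{14}3-8|a|)>1$.
\end{proof}

\end{document}
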